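# Cold Plasmas of Rigid Charges in the Critical and Subcritical Mean-Field Regimes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ rigid charges of radius $R$ coupled to the Maxwell field, with self-interaction, in the mean-field scaling. The energy can stay bounded only if $R\gtrsim 1/N$, which is the scale of the classical electron radius. For monokinetic data we prove the mean-field limit for every sequence of radii $R\to0$ in this range, for as long as the limit remains smooth. The charges need not be separated, and the coupling need not be small.

If $NR\to\infty$, the limit is the monokinetic relativistic Vlasov–Maxwell system and the fields converge strongly. In the critical case $R\sim1/N$, the near fields of the charges retain a finite energy, and Abraham's electromagnetic momentum is added to the mechanical one. In this case we obtain the optimal rate $N^{-1/3}$ for independent initial positions.

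## 1 Introduction

The Vlasov–Maxwell system is the basic model of a collisionless plasma. It is expected to describe many charges that interact through their own electromagnetic field. For point charges this microscopic problem is not defined, since the field is singular on the trajectories. The standard consistent replacement is the Abraham model, in which each particle carries a rigid charge distribution [1, 22].

We study $N$ such particles, with positions $q_i$, velocities $v_i$, charge $1/N$ and mass $m/N$. The charge has the profile $\varphi_R=R^{-3}\varphi(\cdot/R)$, and the speed of light is one. The field solves
$$\partial_tE=\operatorname{curl}B-j_N,\qquad \partial_tB=-\operatorname{curl}E,\qquad \operatorname{div}E=\rho_N,\qquad \operatorname{div}B=0,\tag{1.1}$$
where
$$\rho_N=\frac1N\sum_i\varphi_R(\cdot-q_i),\qquad j_N=\frac1N\sum_iv_i\,\varphi_R(\cdot-q_i).$$
With $p(v)=mv/\sqrt{1-|v|^2}$, the particles move according to
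$$\dot q_i=v_i,\qquad \frac{d}{dt}p(v_i)=\int\varphi_R(x-q_i)\,(E+v_i\times B)\,dx.\tag{1.2}$$

The relevant parameters are
$$\lambda_N:=\frac1{NR},\qquad m_e:=\frac12\iint\frac{\varphi(x)\varphi(y)}{4\pi|x-y|}\,dx\,dy.$$
Gauss's law and $\varphi\ge0$ give $\frac12\int|E|^2\ge m_e\lambda_N$. Hence $\lambda_N$ is bounded along any sequence of solutions with bounded energy. We treat this whole range.

Suppose that $\lambda_N\to\lambda$ and that the initial velocities are close to a function of position. We show that the empirical measure converges to $n(t,x)\,dx\otimes\delta_{u(t,x)}$, where
$$\begin{cases}\partial_tn+\operatorname{div}(nu)=0,\qquad (\partial_t+u\cdot\nabla)P(u)=\bar E+u\times\bar B,\\ \partial_t\bar E=\operatorname{curl}\bar B-nu,\quad\partial_t\bar B=-\operatorname{curl}\bar E,\quad \operatorname{div}\bar E=n,\quad\operatorname{div}\bar B=0.\end{cases}\tag{1.3}$$
In the subcritical case $\lambda=0$ we have $P=p$. Then (1.3) is the monokinetic Vlasov–Maxwell system, also called the cold relativistic Euler–Maxwell system. In the critical case $\lambda>0$ the momentum law changes to
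$$P(v)=p(v)-\lambda\nabla\ell(v),\qquad \ell(v):=m_e(1-|v|^2)\frac{\operatorname{artanh}|v|}{|v|}.\tag{1.4}$$
At small velocities the mass therefore increases by $\frac43\lambda m_e$.

### 1.1 Previous results

The problem connects the theory of mean-field limits with the dynamics of a single extended charge.

**Mean-field limits.** For a fixed regularization, Vlasov limits were proved by Elskens, Kiessling and Ricci [6] for a wave field and by Golse [9] for the Maxwell field. The smallest radius for which we know a derivation of the Vlasov–Maxwell system is $R=N^{-\delta}$ with $\delta<1/12$, due to Lazarovici [17]. These works allow general velocity distributions. Their radii are much larger than the typical distance $N^{-1/3}$, so each charge overlaps with many others.

More is known for instantaneous interactions; see the survey [18]. The closest result is that of Duerinckx and Serfaty [21, Appendix], who derive the pressureless Euler–Poisson system from point charges with monokinetic data. There the self-interaction is removed from the equations and the field has no dynamics. Höfer, Mecherbet and Schubert [10] derive the monokinetic Vlasov–Stokes system from spheres of radius $1/N$.

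**Effective dynamics of extended charges.** The function $\ell$ goes back to Abraham [1]. The resulting effective dynamics of one particle was justified by Komech, Kunze and Spohn [14] for a wave field and by Kunze and Spohn [15] for the Maxwell field. A fixed number of slow charges is treated in [16]. The stability theory of one charge rests on the functional "energy minus velocity times momentum" [2, 12, 14]. Modulated energies have also been used for limits between continuum models with a Maxwell field [3, 20].

**Main novelties.** To our knowledge, this is the first derivation of a continuum plasma model from the Maxwell–Lorentz dynamics with charges smaller than their typical distance. For monokinetic data it passes from $R=N^{-1/12+}$ to the smallest radius compatible with bounded energy. It also identifies the different limit equation at that radius.

We adapt the strategy that Eden and Höfer [5] use for reactive flow around particles of the same critical size $1/N$. They attach a local corrector to each particle, screen it at the interparticle distance, and estimate the corrected error by a relative energy. The empirical measures are compared along a transported coupling. In their problem the correctors change the exchange law, and in ours they change the momentum law.

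**Difficulties in the critical case and ingredients of the proof.** The problem in [5] is dissipative and has fixed, separated centers. Neither property holds here.

First, moving charges can approach and overlap. We choose the screening so that the interaction of nearby correctors has a sign. This is Onsager's smearing argument, as used in [19, 21], applied in the rest frame of each charge.

Second, the near field of a charge has its own dynamics on the time scale $R$. As a result, the derivative of the modulated energy contains terms that are *linear* in the error, with coefficients of order one. We show that these terms are, to leading order, the time derivative of a small functional. That functional is built from a stationary Maxwell cell problem. The terms linear in the particle velocities match because of a virial identity, differentiated in the velocity. This cancellation is the main new step.

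**Limitations and possible generalizations.** All charges have the same sign, and the limit must be monokinetic and smooth. We do not treat general velocity distributions. At these radii, that problem contains the difficulties of the Vlasov–Poisson limit without cut-off. We also leave out the rotation of the charges and the case of vanishing bare mass.

### 1.2 Outline of the paper

Section 2 contains the assumptions, the results and examples. Section 3 collects estimates at a fixed time. Sections 4 and 5 prove the convergence theorems. The cell problem and the well-posedness statements are treated in the appendices.

## 2 Setting and main results

### 2.1 Assumptions and notation

Let $D_r$ be the open ball of radius $r$ around the origin, and let $\gamma(v)=(1-|v|^2)^{-1/2}$. The scalar product and norm of $L^2(\mathbb R^3)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$. We set
$$\varepsilon:=\max\{N^{-1/3},R\},\qquad\text{so that}\qquad R\le\varepsilon,\quad \frac1{N\varepsilon}\le\varepsilon^2.$$

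We assume the following.

**(A1)** The profile $\varphi\in C_c^\infty(D_1)$ is radial and nonnegative, with integral one. Moreover $R\le1$, and $\lambda_N\le\Lambda$ for a fixed $\Lambda$.

**(A2)** The bare momentum in (1.2) is $p=\nabla L_0$, where $L_0\in C^\infty(D_1)$. The Hessian of $L_0$ is bounded above and below by positive multiples of the Hessian of $-\sqrt{1-|v|^2}$.

**(A3)** For some $\lambda\in[0,\Lambda]$, the system (1.3)–(1.4) has a solution on $[0,T]\times\mathbb R^3$ with the following properties. The function $n$ is a bounded, compactly supported probability density in $x$. The velocity satisfies $u\in C^2_b$ and $\sup|u|<1$. The field $\bar F=(\bar E,\bar B)$ belongs to $C_b^1\cap C([0,T];L^2)$.

The usual Abraham model is $L_0=-m\sqrt{1-|v|^2}$. The extra freedom in (A2) is used in Example 2.7. Constants in $\lesssim$ and $O(\cdot)$ depend only on $T,\varphi,L_0,\Lambda$ and the bounds in (A3). We write $A\simeq A'$ if $A\lesssim A'\lesssim A$.

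For $F=(E,B)$ and $v\in\mathbb R^3$, define
$$\mathcal JF=(\operatorname{curl}B,-\operatorname{curl}E),\qquad K_vF=(E+v\times B,\;B-v\times E).$$
The operator $\mathcal J$ is skew-adjoint. The matrix $K_v$ is symmetric, and
$$\tfrac12F\cdot K_vF=\tfrac12|F|^2-v\cdot(E\times B)\ge\tfrac12(1-|v|)|F|^2.$$
We put $K'_w:=K_{v+w}-K_v$, which does not depend on $v$. Superscripts $E$ and $B$ denote the two components of a field with values in $\mathbb R^3\times\mathbb R^3$.

For $|v|<1$ let $A_v=I-v\otimes v$. The fundamental solution of $-\operatorname{div}A_v\nabla$ is
$$G_v(y)=\frac{(\det A_v)^{-1/2}}{4\pi|A_v^{-1/2}y|}.$$
A scalar potential $\Phi$ generates the field $\mathcal S_v[\Phi]:=-(A_v\nabla\Phi,\;v\times\nabla\Phi)$. Its magnetic part is divergence free, its electric part has divergence $-\operatorname{div}A_v\nabla\Phi$, and
$$K_v\,\mathcal S_v[\Phi]=\big(-(1-|v|^2)\nabla\Phi,\;0\big).\tag{2.1}$$

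The field of a unit charge in uniform motion is $F_v=(E_v,B_v):=\mathcal S_v[G_v*\varphi_R]$. By (2.1) and Plancherel's theorem,
$$\tfrac12\langle F_v,K_vF_v\rangle=\tfrac12(1-|v|^2)\langle\varphi_R,G_v*\varphi_R\rangle=\frac{\ell(v)}R.\tag{2.2}$$
Here we used that the mean of $(1-(v\cdot\omega)^2)^{-1}$ over $\omega\in\mathbb S^2$ is $\operatorname{artanh}|v|/|v|$. The expansion
$$\ell(v)=m_e\Big(1-\sum_{k\ge1}\frac{2}{4k^2-1}|v|^{2k}\Big)\tag{2.3}$$
shows that $\ell$ is concave. Hence $\nabla P$ is positive definite.

### 2.2 Well-posedness

**Proposition 2.1.** *Assume (A1) and (A2).*

1. *Let $q_i(0)\in\mathbb R^3$ and $v_i(0)\in D_1$, and let $F(0)\in L^2$ satisfy the divergence constraints in (1.1). Then (1.1)–(1.2) has a unique global solution with $F\in C([0,\infty);L^2)$ and $q_i\in C^2$.*
2. *Let $u_0,\bar F_0\in H^4(\mathbb R^3)$, with $\sup|u_0|<1$ and $\operatorname{div}\bar B_0=0$. Suppose that $\operatorname{div}\bar E_0$ is a compactly supported probability density. Then a solution as in (A3) with these data exists for some $T>0$.*

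Both statements follow from standard arguments, given in Appendix B.

### 2.3 Convergence result in the critical case

We screen each charge by a cloud of size $\varepsilon$, built from a profile that is radial in the rest frame. Set
$$\eta_v(y):=(\det A_v)^{-1/2}\varphi_\varepsilon(A_v^{-1/2}y),\qquad \varrho_v:=\eta_v*\varphi_R,\qquad \Phi_v:=G_v*(\varphi_R-\varrho_v).$$
Write $u_i:=u(t,q_i)$, $w_i:=v_i-u_i$ and $r_{ij}:=|q_i-q_j|$. The local correctors and the corrected field error are
$$S_i:=\frac1N\,\mathcal S_{u_i}[\Phi_{u_i}](\cdot-q_i),\qquad Z:=F-\bar F-\sum_iS_i.$$

We measure the distance between the two solutions by
$$\mathcal E:=\mathcal K+\|Z\|^2+\Pi,\qquad \mathcal K:=\frac1N\sum_i\gamma(v_i)|w_i|^2,\qquad \Pi:=\frac1{N^2}\sum_{i\ne j}\frac{\mathbf 1_{r_{ij}\le4\varepsilon}}{r_{ij}+R}.$$
Finally, let
$$f_N=\frac1N\sum_i\delta_{q_i}\otimes\delta_{v_i},\qquad f=n\,dx\otimes\delta_{u(t,x)},$$
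and let $\mathcal W_k$, $k\in\{1,2\}$, be the Wasserstein distance of order $k$.

**Theorem 2.2.** *Assume (A1)–(A3). There is $\varepsilon_0>0$ such that, if $\varepsilon\le\varepsilon_0$, every solution of (1.1)–(1.2) satisfies*
$$\sup_{[0,T]}\mathcal E\lesssim\mathcal E(0)+\varepsilon^2+|\lambda_N-\lambda|^2,\tag{2.4}$$
$$\sup_{[0,T]}\mathcal W_k(f_N,f)\lesssim\mathcal W_k(f_N(0),f(0))+\mathcal E(0)^{1/2}+\varepsilon+|\lambda_N-\lambda|.\tag{2.5}$$
*The number $\varepsilon_0$ depends on the same quantities as the implicit constants.*

**Remark 2.3.**

1. The theorem holds for every $\lambda\in[0,\Lambda]$. It requires neither smallness of $\mathcal E(0)$ nor a lower bound on the distances $r_{ij}$.
2. The correctors satisfy $\|\sum_iS_i\|_{L^1}\lesssim\varepsilon$. Thus $F\to\bar F$ in $L^1+L^2$ whenever the right side of (2.4) tends to zero. For $\lambda>0$ the convergence is not strong in $L^2$, by (5.1) below.
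3. Since $n$ is bounded, $\mathcal W_k(f_N,f)\gtrsim N^{-1/3}$ for every configuration. The term $\varepsilon$ in (2.5) is therefore optimal when $R\le N^{-1/3}$.

### 2.4 Convergence result in the subcritical case

If $NR\to\infty$, the correctors can be removed from the statement. Put $\mathcal D:=\mathcal K+\|F-\bar F\|^2$.

**Theorem 2.4.** *Assume (A1)–(A3) with $\lambda=0$, and let $\varepsilon\le\varepsilon_0$. Then*
$$\sup_{[0,T]}\big(\mathcal D+\mathcal W_k(f_N,f)^2\big)\lesssim\mathcal D(0)+\mathcal W_k(f_N(0),f(0))^2+N^{-2/3}+R^2+\frac1{NR}.$$

### 2.5 Interpretation and examples

Given the positions $q_i(0)$, write $n_0=n(0)$ and choose
$$v_i(0)=u(0,q_i(0)),\qquad Z(0)=\big(\nabla\Delta^{-1}(\rho_N^\varepsilon-n_0),\,0\big),\qquad \rho_N^\varepsilon:=\frac1N\sum_i\varrho_{u_i}(\cdot-q_i).\tag{2.6}$$
The corresponding field $F(0)$ satisfies the divergence constraints, and
$$\mathcal E(0)=\|\rho_N^\varepsilon-n_0\|_{\dot H^{-1}}^2+\Pi(0).$$

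**Example 2.5 (Independent positions).** Let the $q_i(0)$ be independent with law $n_0$, and use (2.6). Since $n_0$ is bounded, $\mathbb E\,\Pi(0)\lesssim\varepsilon^2$. The variance of $\rho_N^\varepsilon$ in $\dot H^{-1}$ is at most $N^{-1}\sup_x\|\varrho_{u(0,x)}\|^2_{\dot H^{-1}}\lesssim(N\varepsilon)^{-1}$. For the mean, the bound $\varrho_v\lesssim\varepsilon^{-3}\mathbf 1_{D_{2\varepsilon}}$ gives
$$|\langle\mathbb E\rho_N^\varepsilon-n_0,\zeta\rangle|\lesssim\varepsilon^{-3}\int_{D_{2\varepsilon}}\!\int|\zeta(x+y)-\zeta(x)|\,n_0(x)\,dx\,dy\lesssim\varepsilon\|\nabla\zeta\|.$$
Hence $\mathbb E\,\mathcal E(0)\lesssim\varepsilon^2$.

For a compactly supported law on $\mathbb R^3$, the expected $\mathcal W_1$ error of the empirical measure is $O(N^{-1/3})$ [8, Theorem 1]. For $R=1/(\lambda N)$ we conclude that
$$\mathbb E\sup_{[0,T]}\big(\mathcal W_1(f_N,f)+\|Z\|\big)\lesssim N^{-1/3}.$$

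**Example 2.6 (Coulomb data).** In the subcritical case the near fields need no preparation. Take positions and velocities as above, and let
$$F(0)=\bar F(0)+\big(\nabla\Delta^{-1}(\rho_N-n_0),\,0\big).$$
The same calculation, with $\varphi_R$ in place of $\varrho_v$, gives $\mathbb E\,\mathcal D(0)\lesssim R^2+(NR)^{-1}$. Theorem 2.4 then yields convergence whenever $1/N\ll R\ll1$.

**Example 2.7 (A mass counterterm).** The choice $L_0=-m\sqrt{1-|v|^2}+\lambda\ell$ gives $P(v)=m\gamma(v)v$. It satisfies (A2) if $m>\frac43\lambda m_e$.

To see this, write $-\sqrt{1-|v|^2}=-1+\sum_{k\ge1}c_k|v|^{2k}$ and put $a_k=2/(4k^2-1)$. Then $a_1=\frac43c_1$, and
$$\frac{a_{k+1}}{a_k}=\frac{2k-1}{2k+3}<\frac{2k-1}{2k+2}=\frac{c_{k+1}}{c_k}.$$
So $a_k\le\frac43c_k$ for all $k$, and the claim follows from (2.3). With this counterterm, the usual monokinetic Vlasov–Maxwell system is obtained at the critical radius as well.

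## 3 Local correctors and a-priori estimates

The estimates of this section hold at a fixed time and for arbitrary configurations. The parameter $v$ in $F_v$, $\Phi_v$ and $\varrho_v$ ranges over $|v|\le\sup|u|$.

**Lemma 3.1.** *The functions $\Phi_v$ and $\varrho_v$ are nonnegative and vanish outside $D_{2\varepsilon}$. They satisfy*
$$\varrho_v\lesssim\varepsilon^{-3},\qquad\Phi_v\lesssim\frac1{|y|+R},\qquad |F_v|\lesssim\frac1{(|y|+R)^2},\qquad|\mathcal S_v[\Phi_v]-F_v|\lesssim\varepsilon^{-2},\tag{3.1}$$
$$\tfrac12(1-|v|^2)\langle\varphi_R,\Phi_v\rangle=\frac{\ell(v)}R+O(\varepsilon^{-1}).\tag{3.2}$$
*Moreover, there is $c_0\in(0,1)$ such that*
$$(\varphi_R*\Phi_v)(y)\gtrsim\frac1{|y|+R}\qquad\text{for }|y|\le c_0\varepsilon.\tag{3.3}$$

*Proof.* Let $\Gamma_v=G_v-G_v*\eta_v$, so that $\Phi_v=\Gamma_v*\varphi_R$. Newton's theorem in the variable $A_v^{-1/2}y$ shows that $0\le\Gamma_v\le G_v$ and that $\Gamma_v$ vanishes outside $D_\varepsilon$.

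Both $\eta_v$ and $\varrho_v$ are bounded by $C\varepsilon^{-3}\mathbf 1_{D_{2\varepsilon}}$. Their potentials are therefore $O(\varepsilon^{-1})$, with gradients $O(\varepsilon^{-2})$. Together with (2.2), this proves (3.1) and (3.2).

It also gives $\Gamma_v(y)\gtrsim1/|y|$ for $|y|\le2c_0\varepsilon$, if $c_0$ is small. After decreasing $c_0$, we have $\varphi_R*\varphi_R\gtrsim R^{-3}$ on $D_{c_0R}$. Restricting the convolution $(\varphi_R*\varphi_R)*\Gamma_v$ to this ball proves (3.3). ∎

All local quantities will be compared with three weights. With $r=|x-q_i|$, set
$$s_i:=\frac{\mathbf 1_{r\le2\varepsilon}}{N(r+R)^2},\qquad h_i:=\frac{\mathbf 1_{r\le2\varepsilon}}{N(r+R)},\qquad o_i:=h_i+\frac{\mathbf 1_{r\le2\varepsilon}}{N\varepsilon^2}.$$
Then $rs_i\le h_i\lesssim\varepsilon s_i$ and $o_i\lesssim s_i$.

Fix $\chi\in C_c^\infty(D_2;[0,1])$ with $\chi=1$ on $D_1$, and put $\chi_i=\chi((\cdot-q_i)/\varepsilon)$. Lemma 3.1 gives
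$$|S_i|\lesssim s_i,\qquad S_i=\frac1N\chi_iF_{u_i}(\cdot-q_i)+O(o_i).\tag{3.4}$$
By construction,
$$\operatorname{div}S_i^E=\frac1N(\varphi_R-\varrho_{u_i})(\cdot-q_i),\qquad\operatorname{div}Z^E=\rho_N^\varepsilon-n,\qquad\operatorname{div}S_i^B=\operatorname{div}Z^B=0.\tag{3.5}$$
Let $\Pi_0$ be the part of the sum $\Pi$ with $r_{ij}\le c_0\varepsilon$.

**Lemma 3.2.** *The following estimates hold:*
$$\sum_{i\ne j}\int s_is_j\lesssim\Pi\lesssim\Pi_0+\varepsilon^2,\tag{3.6}$$
$$\sum_i\int o_i\Big(|Z|+\sum_js_j\Big)+\sum_i|w_i|\int s_i|Z|\lesssim\mathcal E+\varepsilon^2,\tag{3.7}$$
$$\sum_i\int h_i\Big(|Z|+\sum_js_j\Big)\lesssim\varepsilon(\|Z\|^2+\Pi)+\varepsilon^2,\tag{3.8}$$
$$\sum_i\int h_i\Big(n+\rho_N^\varepsilon+\frac1N\sum_{j\ne i}\varphi_R(\cdot-q_j)\Big)\lesssim\Pi+\varepsilon^2.\tag{3.9}$$

*Proof.* The supports of $s_i$ and $s_j$ meet only if $r_{ij}\le4\varepsilon$, and
$$\int\frac{dx}{(|x|+R)^2(|x-y|+R)^2}\lesssim\frac1{|y|+R}.$$
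This gives the first inequality in (3.6).

For the second, tile space with cubes $Q$ of diameter $c_0\varepsilon$, and let $N_Q$ be the number of centers in $Q$. Each cube lies within distance $4\varepsilon$ of boundedly many others. The number of pairs with $r_{ij}\le4\varepsilon$ is therefore at most a constant times
$$\sum_QN_Q^2=N+\sum_QN_Q(N_Q-1)\lesssim N+\varepsilon N^2\Pi_0.$$
Each pair counted in $\Pi$ but not in $\Pi_0$ contributes $O(N^{-2}\varepsilon^{-1})$. This proves (3.6).

Since $R\ge1/(\Lambda N)$, the diagonal terms satisfy
$$\int s_i^2\lesssim\frac{\lambda_N}N,\qquad\int h_i^2\lesssim\frac\varepsilon{N^2},\qquad\sum_i\int o_is_i\lesssim\frac{\varepsilon^{-1}+\log N}N\lesssim\varepsilon^2.\tag{3.10}$$
Expanding the squares, and using (3.6) and $|w_i|\le2$, we get
$$\Big\|\sum_io_i\Big\|^2\lesssim\Pi+\varepsilon^2,\qquad\Big\|\sum_i|w_i|s_i\Big\|^2\lesssim\Pi+\mathcal K,\qquad\Big\|\sum_ih_i\Big\|^2\lesssim\varepsilon^2\Pi+\frac\varepsilon N.$$
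Young's inequality now bounds the terms containing $Z$ in (3.7) and (3.8). The remaining terms are covered by (3.6), (3.10) and $h_i\lesssim\varepsilon s_i$.

For (3.9), use $\int h_i\lesssim\varepsilon^2/N$ and
$$\int h_i\,(\varphi_R+\varrho_{u_j})(\cdot-q_j)\lesssim\frac{\mathbf 1_{r_{ij}\le4\varepsilon}}{N(r_{ij}+R)}\quad(j\ne i),\qquad\int h_i\,\varrho_{u_i}(\cdot-q_i)\lesssim\frac1{N\varepsilon}.\qquad∎$$

The relative kinetic energy of one particle is
$$\kappa(v|\bar v):=L_0(\bar v)-L_0(v)-p(v)\cdot(\bar v-v).$$

**Lemma 3.3.** *Let $|v|<1$, $|\bar v|\le\sup|u|$ and $w=v-\bar v$. Then*
$$\kappa(v|\bar v)\simeq\gamma(v)|w|^2,\qquad|w||p(v)-p(\bar v)|+|p(v)-p(\bar v)-\nabla p(\bar v)w|\lesssim\gamma(v)|w|^2.$$

*Proof.* By Taylor's formula and (A2), it suffices to prove the first claim for $L_0=-\sqrt{1-|v|^2}$. In that case
$$\kappa(v|\bar v)=\frac{\gamma(v)}2\Big(|w|^2+\big(\sqrt{1-|v|^2}-\sqrt{1-|\bar v|^2}\big)^2\Big),$$
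and the last square is $O(|w|^2)$.

The second claim is Taylor's formula if $|w|\le(1-\sup|u|)/2$. Otherwise it follows from $|p(v)|\lesssim\gamma(v)$, which we obtain by integrating $|\nabla p|\lesssim\gamma^3$ along a ray. ∎

## 4 Passage to the limit in the critical case

### 4.1 The relative energy argument

**The modulated energy.** With $F'=(E',B'):=F-\bar F$, define
$$\mathcal F:=\frac1N\sum_i\kappa(v_i|u_i)+\frac12\langle F',K_uF'\rangle-\frac{\lambda_N}N\sum_i\ell(u_i).\tag{4.1}$$
Here $K_u$ is evaluated at $u(t,x)$. The last term removes the modulated energy of the near fields.

**The cell problem.** Let $\mathbb T(F)=E\otimes E+B\otimes B-\frac12|F|^2I$ be the Maxwell stress. For a matrix $M$ and a vector $b$, set
$$\mathfrak q_{M,b}(F):=M:\mathbb T(F)-b\cdot(E\times B),$$
and, for $F\in L^2$,
$$\mathcal R(v,F):=\int\varphi_R\,My\cdot(E+v\times B)\,dy+\int\mathfrak q_{M,b}(F)\,dy-\frac1R\nabla\ell(v)\cdot(b+Mv).$$

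The partial derivatives of $\mathcal R$ at $(v,F_v)$ are represented by a field $Y$ and a vector $g$. They are given by
$$Y\cdot H=\varphi_R\,My\cdot(H^E+v\times H^B)+D\mathfrak q_{M,b}(F_v)H\qquad(H\in\mathbb R^6),\tag{4.2}$$
$$g\cdot w=\int\varphi_R\,My\cdot(w\times B_v)\,dy-\frac1R\,w\cdot\nabla^2\ell(v)(b+Mv)-\frac1R\nabla\ell(v)\cdot Mw.\tag{4.3}$$

**Lemma 4.1.** *We have $\mathcal R(v,F_v)=0$. Moreover, there are a field $X$ and scalar functions $\theta=(\theta^E,\theta^B)$, smooth in $(v,M,b,y)$, such that*
$$-(v\cdot\nabla+\mathcal J)X=Y+(\nabla\theta^E,\nabla\theta^B),\tag{4.4}$$
$$-\langle\mathcal JX,K'_wF_v\rangle=g\cdot w\qquad\text{for all }w\in\mathbb R^3.\tag{4.5}$$
*For $|v|\le\sup|u|$ and bounded $M,b$, they satisfy*
$$|X|+|\theta|+|\partial_{(v,M,b)}X|\lesssim\frac1{|y|+R},\qquad|\nabla X|\lesssim\frac1{(|y|+R)^2}.\tag{4.6}$$

We prove the lemma in Appendix A. For particle $i$ we use the parameters
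$$v=u_i,\qquad M_i=\nabla u(t,q_i),\qquad b_i=\partial_tu(t,q_i),\qquad y=x-q_i,$$
where $\nabla u$ is the Jacobian matrix. Let $g_i$ be the resulting vector, and put
$$(X_i,Y_i,\theta_i):=\frac1N\chi_i\,(X,Y,\theta).$$
We then define
$$\mathcal L:=\sum_i\Big(\frac{g_i\cdot w_i}{N^2}+\langle Y_i,Z\rangle\Big),\qquad\mathcal C:=\sum_i\langle X_i,F'\rangle.$$

**Relative energy inequality and proof of Theorem 2.2.** The theorem is a consequence of three propositions, which are proved in Sections 4.2–4.4. In each of them (A1)–(A3) hold and $\varepsilon$ is sufficiently small.

**Proposition 4.2.** *There are $c,C>0$ such that*
$$c(\|Z\|^2+\Pi)-C\varepsilon^2\le\frac12\langle F',K_uF'\rangle-\frac{\lambda_N}N\sum_i\ell(u_i)\le C(\|Z\|^2+\Pi+\varepsilon^2).$$

**Proposition 4.3.** *We have*
$$\frac{d\mathcal F}{dt}=\mathcal L+O\big(\mathcal E+\varepsilon^2+|\lambda_N-\lambda|^2\big).$$

**Proposition 4.4.** *We have $|\mathcal C|\lesssim\varepsilon\mathcal E+\varepsilon^2$ and*
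$$\frac{d\mathcal C}{dt}=\mathcal L+O(\mathcal E+\varepsilon^2).$$

*Proof of Theorem 2.2.* Put $\mathcal G:=\mathcal F-\mathcal C+C_1\varepsilon^2$. For $C_1$ large and $\varepsilon$ small, Lemma 3.3 and Propositions 4.2 and 4.4 give $\mathcal G\simeq\mathcal E+\varepsilon^2$. The term $\mathcal L$ cancels in the derivative, so
$$\frac{d\mathcal G}{dt}\lesssim\mathcal G+|\lambda_N-\lambda|^2.$$
Gronwall's lemma proves (2.4).

Let $\Xi_t$ be the flow of $u$, which carries $n(0)$ to $n(t)$. Since $\dot q_i=u(t,q_i)+w_i$ and $u$ is Lipschitz,
$$|q_i(t)-\Xi_t(x)|+|v_i(t)-u(t,\Xi_t(x))|\lesssim|q_i(0)-x|+|w_i(t)|+\int_0^t|w_i|\,ds.$$
Take the $L^k$ norm with respect to an optimal coupling of $f_N(0)$ and $f(0)$, viewed as a measure in $(i,x)$. This yields
$$\mathcal W_k(f_N(t),f(t))\lesssim\mathcal W_k(f_N(0),f(0))+\sup_{[0,t]}\mathcal K^{1/2}.$$
Now (2.5) follows from (2.4). ∎

### 4.2 Proof of Proposition 4.2: Coercivity

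Let $\psi_i:=N^{-1}(1-|u_i|^2)\Phi_{u_i}(\cdot-q_i)$, so that $0\le\psi_i\lesssim h_i$. By (2.1) and $|u(x)-u_i|\lesssim|x-q_i|$,
$$K_uS_i=(-\nabla\psi_i,0)+O(h_i).$$
Since $F'-Z=\sum_iS_i$ and $K_u$ is symmetric,
$$\langle F',K_uF'\rangle=\langle Z,K_uZ\rangle+\sum_i\langle F'+Z,K_uS_i\rangle.$$
We integrate by parts, using $\operatorname{div}E'=\rho_N-n$ and (3.5). The terms $O(h_i)$ are estimated by (3.8). The result is
$$\frac12\langle F',K_uF'\rangle=\frac12\langle Z,K_uZ\rangle+\frac12\sum_i\int\psi_i(\rho_N+\rho_N^\varepsilon-2n)+O\big(\varepsilon(\|Z\|^2+\Pi)+\varepsilon^2\big).$$

The first term on the right is comparable to $\|Z\|^2$. The sum has four contributions.

- By (3.2), the charge of particle $i$ tested against its own $\psi_i$ gives in total $\frac{\lambda_N}N\sum_i\ell(u_i)+O(\varepsilon^2)$.
- The other charges in $\rho_N$ give at least $c\Pi_0$, by (3.3) and $\psi_i\ge0$. They give at most $C(\Pi+\varepsilon^2)$, by (3.9).
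- The contribution of $\rho_N^\varepsilon$ lies between $0$ and $C(\Pi+\varepsilon^2)$, again by (3.9).
- The contribution of $n$ is $O(\varepsilon^2)$.

By (3.6), $\Pi_0\ge c\Pi-C\varepsilon^2$. For small $\varepsilon$, the error $\varepsilon(\|Z\|^2+\Pi)$ can therefore be absorbed. ∎

### 4.3 Proof of Proposition 4.3: Evolution of the modulated energy

We call a term *negligible* if its sum over all particles is $O(\mathcal E+\varepsilon^2+|\lambda_N-\lambda|^2)$.

*Step 1: An exact identity.* A solution of Maxwell's equations with sources $(\rho,j)$ satisfies
$$\frac d{dt}\frac12\|F\|^2=-\langle j,E\rangle,\qquad\partial_t(E\times B)=\operatorname{div}\mathbb T(F)-\rho E-j\times B.\tag{4.7}$$
For fields and sources in $C_tL^2_x$, these identities follow by mollification in $x$.

We apply them to $F'$, whose sources are $\rho_N-n$ and $j_N-nu$, and test the second identity with $u$. A charge element with velocity $v$ contributes $(u-v)\cdot(E'+v\times B')$. This vanishes for the continuum, where $v=u$. Hence
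$$\frac d{dt}\frac12\langle F',K_uF'\rangle=\int\mathfrak q_{\nabla u,\partial_tu}(F')+\frac1N\sum_i\int\varphi_R(x-q_i)\,(u-v_i)\cdot(E'+v_i\times B').$$

For the particles,
$$\frac d{dt}\kappa(v_i|u_i)=w_i\cdot\frac d{dt}p(v_i)-\dot u_i\cdot(p(v_i)-p(u_i)),$$
where $\dot u_i=a_i+M_iw_i$ and $a_i:=b_i+M_iu_i$. Inserting (1.2) and adding, we obtain
$$\frac{d\mathcal F}{dt}=I_1+I_2+I_3+I_4,$$
with
$$\begin{aligned}
I_1&=\frac1N\sum_i\Big[w_i\cdot\big(\varphi_R*(\bar E+v_i\times\bar B)\big)(q_i)-\dot u_i\cdot(p(v_i)-p(u_i))\Big],\\
I_2&=\frac1N\sum_i\int\varphi_R(x-q_i)\,(u-u_i)\cdot(E'+v_i\times B'),\\
I_3&=\int\mathfrak q_{\nabla u,\partial_tu}(F'),\\
I_4&=-\frac1{N^2R}\sum_i\nabla\ell(u_i)\cdot(a_i+M_iw_i).
\end{aligned}$$

*Step 2: The term $I_1$.* We have $\varphi_R*\bar F=\bar F+O(R)$ and $w_i\cdot(v_i\times\bar B)=w_i\cdot(u_i\times\bar B)$. The limit equation gives
$$(\bar E+u\times\bar B)(q_i)=\big(\nabla p(u_i)-\lambda\nabla^2\ell(u_i)\big)a_i.$$
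By Lemma 3.3,
$$\dot u_i\cdot(p(v_i)-p(u_i))=a_i\cdot\nabla p(u_i)w_i+O(\gamma(v_i)|w_i|^2).$$
The matrix $\nabla p$ is symmetric, so the two terms containing it cancel. The remaining error $(R+|\lambda_N-\lambda|)|w_i|$ is handled by Young's inequality. Thus
$$I_1=-\frac1{N^2R}\sum_iw_i\cdot\nabla^2\ell(u_i)a_i+\text{negligible terms}.$$

*Step 3: The term $I_2$.* With $y=x-q_i$, we have
$$\frac1N\varphi_R|u-u_i|\lesssim s_i,\qquad\frac1N\varphi_R|u-u_i-M_iy|\lesssim h_i.$$
Insert $F'=S_i+Z+\sum_{j\ne i}S_j$. The last sum is negligible by (3.6). By (3.4) and (3.7), each of the following replacements costs a negligible term:

- $u-u_i$ by $M_iy$;
- $S_i$ by $N^{-1}F_{u_i}$, since $\chi_i=1$ on the support of $\varphi_R$;
- $v_i$ by $u_i$ in the term containing $Z$.

Up to negligible terms, therefore,
$$I_2=\frac1{N^2}\sum_i\int\varphi_R\,M_iy\cdot\big(E_{u_i}+(u_i+w_i)\times B_{u_i}\big)+\frac1N\sum_i\int\varphi_R\,M_iy\cdot(Z^E+u_i\times Z^B).$$

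*Step 4: The term $I_3$.* Expand the quadratic form at $F'=Z+\sum_iS_i$. The term quadratic in $Z$ is $O(\|Z\|^2)$. The products of two distinct correctors are $O(\Pi)$ by (3.6).

In the other terms we freeze $(\nabla u,\partial_tu)$ at $q_i$, and we replace $S_i$ by $N^{-1}\chi_iF_{u_i}$. Both errors are bounded by $C\int o_i(s_i+|Z|)$, which is negligible by (3.7). Removing $\chi_i$ from the term quadratic in $F_{u_i}$ costs
$$CN^{-2}\int_{|y|>\varepsilon}|y|^{-4}\,dy\lesssim N^{-2}\varepsilon^{-1}$$
per particle. Up to negligible terms,
$$I_3=\frac1{N^2}\sum_i\int\mathfrak q_{M_i,b_i}(F_{u_i})+\frac1N\sum_i\int\chi_i\,D\mathfrak q_{M_i,b_i}(F_{u_i})Z.$$

*Step 5: Conclusion.* By (4.2), the terms containing $Z$ add up to $\sum_i\langle Y_i,Z\rangle$. By (4.3), the remaining terms of $I_1,\dots,I_4$ add up to
$$\frac1{N^2}\sum_i\big(\mathcal R(u_i,F_{u_i})+g_i\cdot w_i\big).$$
Since $\mathcal R(u_i,F_{u_i})=0$ by Lemma 4.1, the total is $\mathcal L$. ∎

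### 4.4 Proof of Proposition 4.4: Cancellation of the linear terms

By (4.6), we have $|X_i|+|\theta_i|\lesssim h_i$ and $|\nabla X_i|\lesssim s_i$. The bound on $\mathcal C$ is then (3.8). From here on, *negligible* means that the sum over $i$ is $O(\mathcal E+\varepsilon^2)$.

The parameters $(u_i,M_i,b_i)$ have bounded time derivatives, because $u\in C^2_b$ and $|v_i|<1$. Hence $\partial_tX_i=-v_i\cdot\nabla X_i+O(h_i)$. Maxwell's equations for $F'$ give
$$\frac d{dt}\langle X_i,F'\rangle=-\langle(v_i\cdot\nabla+\mathcal J)X_i,F'\rangle-\langle X_i^E,j_N-nu\rangle+O\Big(\int h_i|F'|\Big).$$

The last term is negligible by (3.8). The current $nu$ and the currents of the particles $j\ne i$ are negligible by (3.9). The correctors $S_j$ with $j\ne i$ are negligible by (3.6). What remains is $J_i+J_i'$, where
$$\begin{aligned}J_i&=-\langle(v_i\cdot\nabla+\mathcal J)X_i,Z\rangle,\\ J_i'&=-\langle(v_i\cdot\nabla+\mathcal J)X_i,S_i\rangle-\frac1N\langle X_i^E,v_i\varphi_R(\cdot-q_i)\rangle.\end{aligned}$$

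*The term $J_i$.* Replacing $v_i$ by $u_i$ costs $C|w_i|\int s_i|Z|$. Derivatives of the cut-off produce terms $O(o_i)$, so (4.4) becomes
$$-(u_i\cdot\nabla+\mathcal J)X_i=Y_i+(\nabla\theta_i^E,\nabla\theta_i^B)+O(o_i).$$
Both errors are negligible by (3.7). By (3.5), the gradients contribute $-\int\theta_i^E(\rho_N^\varepsilon-n)$, which is negligible by (3.9). Thus $J_i=\langle Y_i,Z\rangle$ up to negligible terms.

*The term $J_i'$.* For a constant vector $v$ and any field $F$, the formula for the curl of a cross product gives
$$(v\cdot\nabla+\mathcal J)F=\mathcal JK_vF+(v\operatorname{div}E,\;v\operatorname{div}B).\tag{4.8}$$
We integrate by parts and apply (4.8) and (3.5). This gives
$$J_i'=\langle X_i,\mathcal JK_{v_i}S_i\rangle-\frac1N\langle X_i^E,v_i\varrho_{u_i}(\cdot-q_i)\rangle.$$
The second term is negligible by (3.9). By (2.1), $\mathcal JK_{u_i}S_i=0$. The first term therefore equals $-\langle\mathcal JX_i,K'_{w_i}S_i\rangle$.

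Now use (3.4) and $\mathcal JX_i=N^{-1}\chi_i\mathcal JX+O(o_i)$. The errors are $O(\int o_is_i)$, and removing the cut-offs costs $O(N^{-2}\varepsilon^{-1})$. Up to negligible terms, (4.5) gives
$$J_i'=-\frac1{N^2}\langle\mathcal JX,K'_{w_i}F_{u_i}\rangle=\frac{g_i\cdot w_i}{N^2}.$$
Summation over $i$ yields $\mathcal L$. ∎

## 5 Passage to the limit in the subcritical case

The function $\ell$ is bounded below by a positive constant on $|v|\le\sup|u|$. The lower bound in Proposition 4.2 therefore implies, for every $\lambda$,
$$\lambda_N+\|Z\|^2+\Pi\lesssim\|F-\bar F\|^2+\varepsilon^2.\tag{5.1}$$
In particular, $\mathcal E(0)\lesssim\mathcal D(0)+\varepsilon^2$.

Conversely, (3.6) and (3.10) give $\|\sum_iS_i\|^2\lesssim\Pi+\lambda_N$. Hence $\mathcal D\lesssim\mathcal E+\lambda_N$ at every time.

Theorem 2.4 now follows from Theorem 2.2 with $\lambda=0$, since $\lambda_N^2\le\Lambda\lambda_N$ and $\varepsilon^2\le N^{-2/3}+R^2$. ∎

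## Appendix A. Proof of Lemma 4.1

By scaling, $F_v$ and $Y$ have the form $R^{-2}(\cdots)(y/R)$. We construct $X$ and $\theta$ in the form $R^{-1}(\cdots)(y/R)$. Then $\mathcal R(v,F_v)$ and both sides of (4.5) scale like $R^{-1}$, so we may take $R=1$.

We say that a function has *order $-k$* if its $y$-derivatives of order $l$ are $O((1+|y|)^{-k-l})$, and if the same holds after differentiation in $(v,M,b)$. The fields $F_v$ and $Y$ have order $-2$.

Let $\partial_wF_v$ be the derivative of $F_v$ with respect to $v$ in the direction $w$. It has order $-2$. Both of its components are divergence free, because the divergences of $F_v$ do not depend on $v$.

Below we repeatedly use that a divergence-free field of order $-2$ is orthogonal to the gradient of a function of order $-1$. This follows by integration by parts, since the boundary term on $\partial D_r$ is $O(1/r)$.

*Step 1: The virial identity.* Differentiate (2.2) in $v$. By (2.1), $\langle\partial_wF_v,K_vF_v\rangle=0$, and hence
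$$\nabla\ell(v)=-\int E_v\times B_v.\tag{A.1}$$
By (4.8) and (2.1), the field $F_v(x-vt)$ solves Maxwell's equations with charge $\varphi(x-vt)$ and current $v\varphi(x-vt)$. The momentum balance (4.7) for this solution reads
$$-v\cdot\nabla(E_v\times B_v)=\operatorname{div}\mathbb T(F_v)-\varphi\,(E_v+v\times B_v).$$
We test it with $My$. This is allowed because the quadratic terms decay like $|y|^{-4}$. We obtain
$$\int\varphi\,My\cdot(E_v+v\times B_v)+\int M:\mathbb T(F_v)=-Mv\cdot\int E_v\times B_v.$$
Together with (A.1), this proves $\mathcal R(v,F_v)=0$ for all $v,M,b$.

Differentiating this identity in $v$, with $M$ and $b$ fixed, gives
$$g\cdot w+\langle Y,\partial_wF_v\rangle=0.\tag{A.2}$$

*Step 2: Solution of the cell problem.* Let $\mathbb P$ be the Helmholtz projection onto divergence-free fields, acting on both components. Define
$$\theta^E=-\Delta^{-1}\operatorname{div}Y^E,\qquad\theta^B=-\Delta^{-1}\operatorname{div}Y^B,$$
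$$X=-(v\cdot\nabla-\mathcal J)\big((v\cdot\nabla)^2-\Delta\big)^{-1}\mathbb PY.$$
On divergence-free fields we have $\mathcal J^2=\Delta$. Hence $-(v\cdot\nabla+\mathcal J)X=\mathbb PY$, which is (4.4).

Since $|\xi|^2-(v\cdot\xi)^2\ge(1-|v|^2)|\xi|^2$, the Fourier multipliers defining $X$ and $\theta$ are smooth in $v$ and in $\xi\ne0$. They are homogeneous of degree $-1$. Their kernels are therefore homogeneous of degree $-2$ and smooth away from the origin [11, Section 7.1].

Convolution with such a kernel maps order $-2$ to order $-1$. For $|y|\le1$ this follows by putting all derivatives on $Y$. For $|y|>1$, split the integral in $z$ with a smooth cut-off at $|y-z|\simeq|y|/4$. In the near part, put the $l$ derivatives on $Y$, which gives $O(|y|\cdot|y|^{-2-l})$. In the far part, put them on the kernel, which gives at most
$$C\int_{|y-z|\gtrsim|y|}|y-z|^{-2-l}(1+|z|)^{-2}\,dz\lesssim|y|^{-1-l}.$$
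This proves (4.6).

*Step 3: Proof of (4.5).* Differentiating (2.1) in $v$ shows that $K'_wF_v+K_v\partial_wF_v$ is a pair of gradients of functions of order $-1$. Since $\mathcal JX$ is divergence free,
$$-\langle\mathcal JX,K'_wF_v\rangle=\langle K_v\mathcal JX,\partial_wF_v\rangle.$$
The identity $v\times\operatorname{curl}V=\nabla(v\cdot V)-v\cdot\nabla V$ gives
$$K_v\mathcal JX=(v\cdot\nabla+\mathcal J)X-\big(\nabla(v\cdot X^E),\nabla(v\cdot X^B)\big).$$
By (4.4), the right side equals $-Y$ up to gradients of functions of order $-1$. These are orthogonal to $\partial_wF_v$. Therefore, by (A.2),
$$-\langle\mathcal JX,K'_wF_v\rangle=-\langle Y,\partial_wF_v\rangle=g\cdot w.\qquad∎$$

## Appendix B. Proof of Proposition 2.1

*The microscopic problem.* By (A2), the map $p$ is strongly monotone, and $|p(v)|\to\infty$ as $|v|\to1$. It is thus a diffeomorphism from $D_1$ onto $\mathbb R^3$ with Lipschitz inverse.

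In the variables $(F,q_i,p(v_i))\in L^2\times\mathbb R^{6N}$, the system is a locally Lipschitz perturbation of the unitary group generated by $\mathcal J$. It therefore has a unique local mild solution. The bounds
$$|v_i|<1,\qquad\|j_N\|\le\|\varphi_R\|,\qquad\Big|\frac d{dt}p(v_i)\Big|\le2\|\varphi_R\|\|F\|$$
exclude blow-up. The constraints propagate because $\partial_t\rho_N+\operatorname{div}j_N=0$.

*The limit problem.* Eliminate $n$ and consider
$$\partial_t\bar F=\mathcal J\bar F-(u\operatorname{div}\bar E,\;u\operatorname{div}\bar B),\qquad(\partial_t+u\cdot\nabla)u=(\nabla P(u))^{-1}(\bar E+u\times\bar B).$$
By (4.8), the first equation has principal part $\mathcal JK_u-u\cdot\nabla$. Multiplication by $K_u$ makes its coefficient matrices symmetric. The system is thus symmetric hyperbolic on $\{|u|<1\}$.

Such a system has a local solution in $C_tH^s\cap C^1_tH^{s-1}$ for $H^s$ data with $s>5/2$, provided the data take values in a compact subset of the domain of hyperbolicity [13]. With $s=4$, the equations and the Sobolev embedding give the regularity in (A3).

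Finally, $\operatorname{div}\bar E$ and $\operatorname{div}\bar B$ both solve the continuity equation with velocity $u$. Hence $\operatorname{div}\bar B$ remains zero, and $n:=\operatorname{div}\bar E$ remains a compactly supported probability density. ∎
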